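\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\bR{\mathbb{R}}
\def\cH{\mathcal{H}}
\def\cA{\mathcal{A}}
\def\cS{\mathcal{S}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{Hardt--Simon Foliations for General Elliptic Integrands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study singular minimizers of the anisotropic perimeter
\[
P_\phi(E)=\int_{\partial^*E}\phi(\nu_E)\,d\cH^{n-1},
\]
where $\phi$ is a smooth elliptic integrand on $\bR^n$, not necessarily even. We show that every component of the complement of a minimizing cone is foliated by the dilations of a smooth minimizing radial graph. No symmetry is assumed, and the singular set of the cone is arbitrary. This extends theorems of Hardt--Simon and Z.~Wang from the area to all elliptic integrands. When $\phi$ is even and the cone has an isolated singularity, the foliation is unique, and singularities modelled on such cones disappear under one-sided perturbations. We also prove that generic minimizers are smooth in dimensions $n\le10$ for all integrands close to the area, with no assumption on blow-ups. The construction of the foliation rests on comparing a minimizer with its translates and uses no monotonicity formula.
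\end{abstract}

\section{Introduction}

Fix $n\ge4$, and let $\phi:\bR^n\to\bR$ be an integrand with the following properties:
\begin{itemize}
\item[(C1)] $\phi$ is convex and positively homogeneous of degree one, and $\alpha|\xi|\le\phi(\xi)\le\alpha^{-1}|\xi|$ for some $\alpha>0$.
\item[(C2)] $\phi$ is smooth away from the origin, and $D^2\phi(\xi)p\cdot p\ge\alpha|p|^2$ whenever $|\xi|=1$ and $p\perp\xi$.
\end{itemize}
These two conditions are in force throughout. Two of our theorems also require
\begin{itemize}
\item[(C3)] $\phi(-\xi)=\phi(\xi)$ for all $\xi$.
\end{itemize}
If $E$ has locally finite perimeter and outer unit normal $\nu_E$, and $U$ is a Borel set, we put
\[
P_\phi(E;U):=\int_{\partial^*E\cap U}\phi(\nu_E)\,d\cH^{n-1}.
\]
The next inequality follows from convexity and the coarea formula, so it does not depend on C3.

\begin{lemma}[Lemma 2.2 in \cite{JMN}]\label{submod}
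$P_\phi(E_1\cup E_2;U)+P_\phi(E_1\cap E_2;U)\le P_\phi(E_1;U)+P_\phi(E_2;U)$.
\end{lemma}

\begin{definition}
A set $E$ is minimizing in an open set $\Omega$ if $P_\phi(E;U)\le P_\phi(G;U)$ whenever $U$ is open and $E\triangle G\Subset U\Subset\Omega$. A minimizing cone is a set $E\ne\varnothing,\bR^n$ which is minimizing in $\bR^n$ and satisfies $\lambda E=E$ for all $\lambda>0$. A blow-up of $E$ at $x$ is an $L^1_{loc}$ limit of $(E-x)/r_k$ with $r_k\to0$.
\end{definition}

We always use the open representative of a minimizing set, whose boundary in $\Omega$ is the support of $D\chi_E$. The points of $\Omega$ near which $\partial E$ is a smooth hypersurface form $\reg\partial E$, and the rest of $\partial E\cap\Omega$ is $\sing\partial E$.

Bombieri, De Giorgi and Giusti \cite{BDG} proved that the Simons cone minimizes area by foliating its complement with smooth minimal hypersurfaces. Hardt and Simon \cite{HS} showed that such a foliation exists, and is unique, for every area minimizing cone with an isolated singularity. They deduced that generic area minimizers in $\bR^8$ are smooth. Existence for arbitrary area minimizing cones was proved by Wang \cite{Wang} (see also \cite{Lohkamp}), and generic smoothness is now known up to dimension $11$ \cite{CMS1,CMS2,CMSW}. These works rely on the monotonicity formula, directly and through the Harnack inequality of Bombieri and Giusti \cite{BG} and the strict maximum principle of Simon \cite{Simon87}.

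No such formula is available for general $\phi$ (see \cite{Allard} and the survey \cite{DeRosa}). Minimizers are smooth when $n\le3$, and when $n\le7$ if $\phi$ is close to the area integrand \cite{SSA}. On the other hand, Morgan \cite{Morgan} found a singular minimizing cone in $\bR^4$. Mooney and Yang \cite{MY1,MY2} constructed foliations for the cones over products of spheres, using specially designed symmetric integrands and ordinary differential equations, and used them to solve the anisotropic Bernstein problem. To our knowledge it has been open whether a general anisotropic minimizing cone has a foliation, or can even be approximated by smooth minimizers. Our main result answers both questions.

\begin{theorem}[Existence]\label{existence}
Let $E$ be a minimizing cone and let $W$ be a connected component of $E$. There is an open set $F\subset W$, minimizing in $\bR^n$, whose boundary $S$ is a smooth hypersurface contained in $W$. Every ray of $W$ meets $S$ exactly once, and $x\cdot\nu_F<0$ on $S$. In particular the hypersurfaces $\lambda S$, $\lambda>0$, foliate $W$, and $\lambda F\to W$ as $\lambda\to0$.
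\end{theorem}

The theorem also applies on the other side of the cone, because $\bR^n\setminus\overline E$ is minimizing for $\xi\mapsto\phi(-\xi)$. Consequently, whenever a cone is minimizing, this can be proved by a foliation.

\begin{corollary}\label{calibration}
Let $E$ be a minimizing cone. There is a continuous function $u$, positively homogeneous of degree one, with $\{u>0\}=E$ and $\{u=0\}=\partial E$, which is smooth with $\nabla u\neq0$ outside $\partial E$. The vector field $T=D\phi(-\nabla u)$ extends continuously to $\reg\partial E$ with the value $D\phi(\nu_E)$, and $\dv T=0$ in $\bR^n$. Thus $T$ calibrates all the sets $\{u>t\}$.
\end{corollary}

We also prove the following results on uniqueness and on the removal of singularities.

\begin{theorem}[Uniqueness]\label{uniqueness}
Assume C3, and let $E$ be a minimizing cone such that $\partial E\setminus\{0\}$ is smooth. Then $E$ is connected. The only subsets of $E$ which are minimizing in $\bR^n$ are $\varnothing$, $E$, and the dilations of the set $F$ of Theorem \ref{existence}.
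\end{theorem}

When $E$ is a halfspace this is a halfspace theorem, for which see Yang \cite{Yang}.

\begin{theorem}[Removal of Singularities]\label{removal}
Assume C3, and let $E$ be minimizing in $\Omega$. Suppose that every blow-up of $E$ at a singular point is a cone which is smooth away from its vertex. Let $E_j\subset E$ be minimizing in $\Omega$, with $E_j\to E$ and $\partial E_j\cap\partial E\cap\Omega=\varnothing$. Then on each compact subset of $\Omega$, $\partial E_j$ is smooth for large $j$. In particular, $E$ is a limit of smooth minimizers in every ball $B\Subset\Omega$. If $n=4$, it is enough to suppose that the blow-ups are cones.
\end{theorem}

Near the area integrand no hypothesis on blow-ups is needed. For $n\ge8$ let
\[
\kappa:=\frac{n-3}2-\sqrt{\frac{(n-3)^2}4-(n-2)}\ \in(1,2].
\]

\begin{theorem}[Generic Regularity]\label{generic}
For $n\ge8$ and $\eta>0$ there is $\epsilon>0$ with the following property. Suppose that $\|\phi-1\|_{C^4(S^{n-1})}\le\epsilon$, and that $u$ is a locally Lipschitz function in $\Omega$ whose superlevel sets are minimizing. Then for almost every $t$, the set $\sing\partial\{u>t\}$ has Hausdorff dimension at most $n-9-\kappa+\eta$, and it is empty if this number is negative. In particular, if $n\le10$ and $\phi$ is close enough to the area integrand, then $\partial\{u>t\}$ is smooth for almost every $t$.
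\end{theorem}

Such functions $u$ arise as solutions of $\phi$-least gradient problems with $C^{1,1}$ data on uniformly convex domains \cite[Theorems 1.12 and 3.1]{FM}. The superlevel sets then solve a one-parameter family of Plateau problems.

Our starting point is an idea of Fotouhi and Moradifam \cite[Section 4]{FM}, who build on \cite{JMN}. They show that two minimizers which are strictly ordered on the boundary of a domain remain strictly ordered inside. To do so they translate one of them, cut and paste by Lemma \ref{submod}, and use the smallness of the singular set. We apply this to all small translates of a cone $E$ at once. Their intersection $E_\delta$ is a barrier which avoids the vertex, and it satisfies $\lambda E_\delta\subset E_\delta$ for $\lambda\ge1$. The smallest minimizer with boundary data $E_\delta$ inherits both properties. As in \cite{HS}, the set $F$ is a rescaled limit of such minimizers, and as in \cite{Wang}, its smoothness comes from a lower bound for the Jacobi field $-x\cdot\nu_F$. We obtain this bound from the Sobolev inequality alone, so we need neither the Harnack inequality of \cite{BG} nor connectedness of the regular set. The same bound shows that the leaves fill the whole of $W$. The proof of Theorem \ref{generic} adapts the scheme of \cite{CMS2} to a setting in which only most scales are conical.

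\begin{remark}
For a general $\phi$ we do not know whether the hypothesis on blow-ups in Theorem \ref{removal} can be dropped, even for $n=4$. We also do not treat uniqueness for cones with non-isolated singularities. For the area, see \cite{ES}.
\end{remark}

\section{Structure of minimizers}

This section concerns a single minimizer, and its main result is Proposition \ref{lower}. The constants $c$ and $C$ depend only on $n$, $\alpha$ and $\|\phi\|_{C^4(S^{n-1})}$. We take the following facts from the regularity theory.

\begin{theorem}[\cite{SSA}; see also Section 2 of \cite{DPM}]\label{known}
Let $E$ be minimizing in $\Omega$.
\begin{itemize}
\item[(i)] If $x\in\partial E$ and $B_{2r}(x)\subset\Omega$, then $cr^{n-1}\le\cH^{n-1}(\partial E\cap B_r(x))\le Cr^{n-1}$. Both $E$ and its complement have volume at least $cr^n$ in $B_r(x)$.
\item[(ii)] $\cH^{n-3}(\sing\partial E)=0$.
\item[(iii)] Let $\phi_k\to\phi$ in $C^4(S^{n-1})$, and let $E_k$ be minimizing for $\phi_k$ in $\Omega$. A subsequence converges in $L^1_{loc}$ to a set $G$ which is minimizing for $\phi$. The perimeter measures converge weakly, and the boundaries converge locally in Hausdorff distance. Near each point of $\reg\partial G$, the boundaries are normal graphs over $\partial G$ which tend to zero in $C^3$.
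\item[(iv)] If for some fixed vector $e$ the function $e\cdot\nu_E$ has a positive lower bound on $\reg\partial E$ near $x\in\partial E$, then $x\in\reg\partial E$.
\end{itemize}
\end{theorem}

In (iv) the boundary is a Lipschitz graph near $x$ \cite[Theorem 4.8]{Giusti}, and it is smooth by the De Giorgi--Nash theorem.

On $\reg\partial E$, let $A$ be the shape operator and let $\cA$ be the restriction of $D^2\phi(\nu_E)$ to the tangent space. The Euler--Lagrange equation is $\tr(\cA A)=0$. Its linearization is
\[
Lh:=\dv(\cA\nabla h)+\tr(\cA A^2)\,h,
\]
see \cite{CvdM}. Solutions of $Lh=0$ are called Jacobi fields. Since the problem is invariant under translations and dilations, $e\cdot\nu_E$ and $x\cdot\nu_E$ are Jacobi fields. We have $\tr(\cA A^2)\ge0$, so a Jacobi field $h\ge0$ satisfies $\dv(\cA\nabla h)\le0$. On each component of $\reg\partial E$ it is therefore either positive or identically zero.

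\begin{remark}\label{linearize}
Let $E_k\subset E$ be minimizers converging to $E$, let $R$ be a component of $\reg\partial E$, and let $p\in R$. Over compact subsets of $R$, $\partial E_k$ is the graph $\{y-\psi_k(y)\nu_E(y)\}$ of a function $\psi_k\ge0$. This function solves a linear elliptic equation whose coefficients converge to those of $L$. If $\psi_k(p)>0$ for all $k$, the classical Harnack and Schauder estimates show that a subsequence of $\psi_k/\psi_k(p)$ converges locally uniformly to a positive Jacobi field on $R$.
\end{remark}

Put $q=\frac{2(n-1)}{n-3}$. The next lemma is proved as for the area (cf.\ \cite{BG}).

\begin{lemma}\label{sobolev}
Let $E$ be minimizing in a ball $B$. Every Lipschitz function $f$ with compact support in $\reg\partial E$ satisfies $\|f\|_{L^q(\partial E)}\le C\|\nabla f\|_{L^2(\partial E)}$.
\end{lemma}

\begin{proof}
Let $D\subset\reg\partial E$ be a compact smooth domain, and take a ball $B'$ with $D\Subset B'\Subset B$. By the isoperimetric theorem of \cite{FF}, the boundary of $D$ bounds an integral current $Q$ of mass at most $C\cH^{n-2}(\partial D)^{\frac{n-1}{n-2}}$. After projecting onto a smaller closed ball, we may assume that $Q$ is supported in $B'$. The cycle $Q-[D]$ is the boundary of an integer valued $BV$ function $g$ with compact support in $B'$. With $v=\chi_E+g$, minimality and the coarea formula give
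\[
P_\phi(E;B')\le P_\phi(\{v\ge1\};B')\le\int_{B'}\phi(-Dv)\le P_\phi(E;B')-\alpha\cH^{n-1}(D)+\alpha^{-1}\mathbf M(Q).
\]
Hence $\cH^{n-1}(D)\le C\cH^{n-2}(\partial D)^{\frac{n-1}{n-2}}$. This gives the $L^1$ Sobolev inequality by the coarea formula. Applying it to a power of $|f|$ gives the lemma.
\end{proof}

\begin{lemma}\label{moser}
Let $E$ be minimizing in $B_{2r}(x)$. Let $f\ge0$ be bounded and locally Lipschitz on $\reg\partial E$, with $\dv(\cA\nabla f)\ge0$ weakly. Then for every $p\ge1$ and every Lipschitz function $\zeta$ with compact support in $B_{2r}(x)$,
\begin{equation}\label{cacc}
\|\zeta f^p\|^2_{L^q(\partial E)}\le C\int_{\partial E}|\nabla\zeta|^2f^{2p}.
\end{equation}
Moreover,
\begin{equation}\label{sup}
\sup_{\reg\partial E\cap B_{r/2}(x)}f^2\le Cr^{1-n}\int_{\partial E\cap B_r(x)}f^2.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\zeta$ vanishes near $\sing\partial E$. Testing with $\zeta^2f^{2p-1}$ gives $\int\zeta^2|\nabla f^p|^2\le C\int|\nabla\zeta|^2f^{2p}$, and \eqref{cacc} follows from Lemma \ref{sobolev}.

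In general, cover $\sing\partial E\cap\operatorname{spt}\zeta$ by finitely many balls with $\sum r_i^{n-3}<1/j$. Let $\zeta_j$ be the minimum of standard cutoff functions which vanish on these balls and equal one outside their doubles. Then $\zeta_j\to1$ on $\reg\partial E$, and $\int_{\partial E}|\nabla\zeta_j|^2\le C/j$ by Theorem \ref{known}(i). Since $f$ is bounded, we can pass to the limit in \eqref{cacc} for $\zeta\zeta_j$.

Inequality \eqref{sup} follows by Moser's iteration of \eqref{cacc} with $p=(q/2)^i$, $i\ge0$.
\end{proof}

\begin{proposition}\label{lower}
Let $E$ be minimizing in $\Omega$, let $R$ be a nonempty union of components of $\reg\partial E$, and let $B_{2r}(x)\subset\Omega$.
\begin{itemize}
\item[(a)] There is $c_0>0$ such that, if $h>0$ is a Jacobi field on $R$ and
\[
\cH^{n-1}(\{h<k\}\cap R\cap B_r(x))\le c_0r^{n-1},
\]
then $h\ge k/2$ on $R\cap B_{r/2}(x)$. In particular $\inf_{R\cap Z}h>0$ for every compact $Z\subset\Omega$.
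\item[(b)] If $x\in\overline R$, then $\cH^{n-1}(R\cap B_r(x))\ge cr^{n-1}$.
\item[(c)] If $\Omega$ is a ball, then $R$ is not relatively compact in $\Omega$.
\end{itemize}
\end{proposition}

\begin{proof}
For (a), apply \eqref{sup} to the function which equals $(k-h)_+$ on $R$ and zero on the other components. Since $h>0$, the measure of $\{h<k\}\cap R\cap B_r(x)$ tends to zero with $k$, which gives the last assertion. For (b), apply \eqref{sup} to $\chi_R$. For (c), apply \eqref{cacc} to $\chi_R$ with $\zeta=1$ near $\overline R$.
\end{proof}

If $E$ is a minimizing cone, every component of $\reg\partial E$ is invariant under dilations and has the origin in its closure. By (b) there are only finitely many of them.

\begin{lemma}\label{component}
If $E$ is minimizing in $\bR^n$, so is every connected component $W$ of $E$.
\end{lemma}

\begin{proof}
Since $\partial W\subset\partial E$, the set $W$ has locally finite perimeter. Near a regular point of $\partial E$, the set $E$ coincides either with $W$ or with $E\setminus W$. Hence $P_\phi(E;\cdot)=P_\phi(W;\cdot)+P_\phi(E\setminus W;\cdot)$. If $G\triangle W\Subset U$, then
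\[
P_\phi(E;U)\le P_\phi(G\cup(E\setminus W);U)\le P_\phi(G;U)+P_\phi(E\setminus W;U),
\]
and so $P_\phi(W;U)\le P_\phi(G;U)$.
\end{proof}

\section{Maximum and comparison principles}

We now compare pairs of minimizers. Lemma \ref{touch}, Lemma \ref{smallest} and Theorem \ref{translate} are versions of arguments in \cite[Section 4]{JMN} and \cite[Section 4]{FM}. We include the proofs because we do not assume C3.

\begin{lemma}\label{touch}
Let $E_1$ and $E_2$ be minimizing in $\Omega$, one contained in the other. If a component $R$ of $\reg\partial E_1$ meets $\reg\partial E_2$, then $R\subset\partial E_2$, and $E_1=E_2$ near each point of $R\setminus\sing\partial E_2$.
\end{lemma}

\begin{proof}
Near a point which is regular for both sets, the boundaries are ordered graphs with the same orientation, and they solve the same elliptic equation. By Hopf's maximum principle they coincide there. Thus $R\cap\reg\partial E_2$ is open and closed in $R\setminus\sing\partial E_2$. The latter set is connected and dense in $R$, because $\sing\partial E_2$ is closed and $\cH^{n-2}$-null.
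\end{proof}

Given a ball $B$ and a set $G$ of finite perimeter near $\overline B$, consider the problem
\begin{equation}\label{dirichlet}
\min\{P_\phi(H;\overline B):\ H\setminus B=G\setminus B\}.
\end{equation}
It has solutions by the direct method. By Lemma \ref{submod}, the intersection of two solutions is a solution. Hence a solution of least volume in $B$ is contained in all the others. We denote it by $m(G,B)$.

\begin{lemma}\label{smallest}
\begin{itemize}
\item[(a)] If $G_1\subset G_2$ near $\partial B$, then $m(G_1,B)\cap B$ is contained in every solution of \eqref{dirichlet} with data $G_2$.
\item[(b)] If $B\subset B'$ and $H=m(G,B')$, then $H=m(H,B)$.
\item[(c)] If $E$ is minimizing in a neighborhood of $\overline B$, then $m(E,B)=E$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $H_1=m(G_1,B)$, and let $H_2$ be a solution with data $G_2$. Near $\overline B$, the sets $H_1\cap H_2$ and $H_1\cup H_2$ are admissible for the data $G_1$ and $G_2$ respectively. By Lemma \ref{submod} both are solutions. Hence $H_1\subset H_1\cap H_2$ in $B$.

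(b) The set $H$ solves the problem in $B$ with its own data, so $m(H,B)\subset H$. The set $m(H,B)$ solves the problem in $B'$ with data $G$, so $H\subset m(H,B)$.

(c) The set $H=m(E,B)$ is contained in $E$ and has the same energy. Hence both sets are minimizing in some ball $B'\Supset B$. By Proposition \ref{lower}(c), every component of $\reg\partial E\cap B'$ contains a point outside $\overline B$, where $H=E$. By Lemma \ref{touch}, $\cH^{n-1}$-almost all of $\partial E$ belongs to $\partial H$, with the same normal. Since the energies agree, $\partial H$ has no further area. Thus $D\chi_H=D\chi_E$ and $H=E$.
\end{proof}

\begin{theorem}\label{translate}
Let $E_1$ and $E_2$ be minimizing in $\bR^n$, and let $B$ be a ball.
\begin{itemize}
\item[(a)] If $E_1\subset E_2$ near $\partial B$, then $E_1\cap B\subset E_2$.
\item[(b)] If $\overline{E_1}\cap\partial B\subset E_2$, then $\dist(E_1\cap B,E_2^c)\ge\dist(\overline{E_1}\cap\partial B,E_2^c)>0$.
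\end{itemize}
\end{theorem}

\begin{proof}
Part (a) follows from Lemma \ref{smallest}(a) and (c). For (b), apply (a) to $E_1$ and $E_2+y$, for every $y$ with $|y|<\dist(\overline{E_1}\cap\partial B,E_2^c)$.
\end{proof}

The next proposition provides the approximating minimizers. For an open set $E$ put
\[
E_\delta:=\{x:\dist(x,E^c)\ge\delta\}=\bigcap_{|y|<\delta}(E+y).
\]
By the coarea formula, $E_\delta$ has locally finite perimeter for almost every $\delta>0$. We only use such $\delta$.

\begin{proposition}\label{approx}
Let $E$ be minimizing in a neighborhood of $\overline B$, with $\cH^{n-1}(\partial E\cap\partial B)=0$, and let $F_\delta=m(E_\delta,B)$. Then $F_\delta\subset E_\delta$ for small $\delta$, and $F_\delta\to E$ in $L^1(B)$ as $\delta\to0$. If $E$ is a minimizing cone and $B=B_1(0)$, then also
\begin{equation}\label{monotone}
\lambda F_\delta\subset F_\delta\qquad\text{for all }\lambda\ge1.
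\end{equation}
\end{proposition}

\begin{proof}
For $|y|<\delta$, the set $E+y$ is minimizing near $\overline B$ and contains $E_\delta$. By Lemma \ref{smallest}(a) it contains $F_\delta$. Hence $F_\delta\subset E_\delta$.

The outer traces of $E_\delta$ on $\partial B$ converge in $L^1(\partial B)$ to that of $E$. A change of the outer trace changes $P_\phi(\cdot\,;\overline B)$ by at most $C$ times its $L^1$ norm. Therefore
\[
P_\phi\big((F_\delta\cap B)\cup(E\setminus B);\overline B\big)\le P_\phi(E;\overline B)+o(1).
\]
By lower semicontinuity, every limit of the sets on the left is a solution of \eqref{dirichlet} with data $E$. It is contained in $E$, so it equals $E$ by Lemma \ref{smallest}(c).

Now let $E$ be a cone and let $\lambda\ge1$. Then $\lambda F_\delta\subset\lambda E_\delta=E_{\lambda\delta}\subset E_\delta$, which proves \eqref{monotone} outside $B$. By scaling, $\lambda F_\delta=m(\lambda E_\delta,\lambda B)$. Thus $\lambda F_\delta=m(\lambda F_\delta,B)$ by Lemma \ref{smallest}(b), and Lemma \ref{smallest}(a) gives \eqref{monotone} in $B$.
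\end{proof}

\section{Existence}

Here we prove Theorem \ref{existence} and Corollary \ref{calibration}. Write $V(G,r)=r^{-n}|G\cap B_r(0)|$. For a cone this does not depend on $r$, and we write $V(G)$. We first show that a minimizing cone cannot be approximated from inside by other minimizing cones.

\begin{lemma}\label{gap}
Let $E$ be a connected minimizing cone. There is $\eta\in(0,V(E))$ such that every minimizing cone $E'\subset E$ with $V(E')\ge V(E)-\eta$ equals $E$.
\end{lemma}

\begin{proof}
Let $E_k\subset E$ be minimizing cones with $E_k\to E$. We must show that $E_k=E$ for large $k$.

Take a component $R$ of $\reg\partial E$, a point $p\in R$, and the functions $\psi_k$ of Remark \ref{linearize}. They are homogeneous of degree one. If $\psi_k(p)>0$ for infinitely many $k$, we obtain a Jacobi field $h>0$ on $R$ with $h(\lambda p)=\lambda h(p)$. This contradicts Proposition \ref{lower}(a) as $\lambda\to0$. Hence $\psi_k(p)=0$ for large $k$, and $R\subset\partial E_k$ by Lemma \ref{touch}. There are finitely many components, so $\partial E\subset\partial E_k$ for large $k$, and the normals agree almost everywhere on $\partial E$.

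Suppose that a component of $\reg\partial E_k$ is not contained in $\partial E$. By Lemma \ref{touch} it is disjoint from $\reg\partial E$. Proposition \ref{lower}(b) then gives $P_\phi(E_k;B_1)\ge P_\phi(E;B_1)+c$. For large $k$ this contradicts the convergence of the perimeter measures. So $\partial E_k=\partial E$, and $E_k=E$ because $E$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{existence}]
The component $W$ is a cone, and it is minimizing by Lemma \ref{component}. We may therefore assume that $E=W$. The argument has five steps.

{\it Step 1: Construction of $F$.} Let $\eta$ be given by Lemma \ref{gap}, and let $F_\delta$ be given by Proposition \ref{approx} with $B=B_1(0)$. By \eqref{monotone}, the continuous function $r\mapsto V(F_\delta,r)$ is nondecreasing. It vanishes for $r\le\delta$, since $F_\delta\subset E_\delta$. For each fixed $r\le1$ it tends to $V(E)$ as $\delta\to0$. So there are radii $r_\delta\to0$ with $V(F_\delta,r_\delta)=V(E)-\eta$. A subsequence of $F_\delta/r_\delta$ converges to a set $F\subset E$ which is minimizing in $\bR^n$ and satisfies
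\[
V(F,1)=V(E)-\eta,\qquad \lambda F\subset F\quad\text{for }\lambda\ge1.
\]
In particular $F\ne\varnothing$ and $F\ne E$. As $\lambda$ decreases to $0$, the sets $\lambda F$ increase to a minimizing cone $E'\subset E$ with $V(E')\ge V(F,1)$. By Lemma \ref{gap},
\begin{equation}\label{blowdown}
\lambda F\to E\qquad\text{as }\lambda\to0.
\end{equation}
The Jacobi field $h=-x\cdot\nu_F$ is nonnegative on $\reg\partial F$. On each component it is either positive or identically zero.

{\it Step 2: $0\notin\partial F$.} Suppose that $0\in\partial F$, and let $R$ be the union of the components on which $h>0$. By Proposition \ref{lower}(a), there is $\rho\in(0,1)$ with $h\ge\rho$ on $R\cap B_1(0)$. Since $h\le|x|$, the set $R$ does not meet $B_\rho(0)$. Hence $x\cdot D\chi_F=0$ in $B_\rho(0)$, and $F$ coincides there with a cone $E_0$. This cone is the limit of $\lambda F$ as $\lambda\to\infty$, so it is a minimizing cone contained in $F$.

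Every component of $\reg\partial E_0$ meets $B_\rho(0)$. By Lemma \ref{touch}, $\partial E_0\subset\partial F$, and hence $\partial E_0\subset\partial(\lambda F)$ for all $\lambda>0$. From \eqref{blowdown} and the convergence of the boundaries we get $\partial E_0\subset\partial E$. Thus $E_0$ is a nonempty open and relatively closed subset of the connected set $E$. This gives $E=E_0\subset F$, a contradiction.

{\it Step 3: $h>0$ on $\reg\partial F$.} Suppose that $h=0$ on a component $R$. By Theorem \ref{known}(ii), the union of the rays through $\sing\partial F$ is $\cH^{n-1}$-null. So there is $p\in R$ whose ray does not meet $\sing\partial F$. The set $\{\lambda>0:\lambda p\in R\}$ is open, because the radial vector field is tangent to $R$. It is closed in $(0,\infty)$ by the choice of $p$. Hence the whole ray lies in $R$, and $0\in\partial F$. This contradicts Step 2.

{\it Step 4: $S=\partial F$ is smooth.} Let $x_0\in\partial F$. By Step 3 and Proposition \ref{lower}(a), there is $k>0$ with $-x\cdot\nu_F\ge k$ on $\reg\partial F\cap B_1(x_0)$. Hence $-x_0\cdot\nu_F\ge k/2$ on $\reg\partial F$ near $x_0$, and $x_0$ is regular by Theorem \ref{known}(iv).

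{\it Step 5: The foliation.} Let $x\in S$. Since $x\cdot\nu_F<0$, we have $\lambda x\in F$ for $\lambda$ slightly larger than $1$, and hence for all $\lambda>1$. It follows that $x\in E$, and that a ray meets $S$ at most once. By \eqref{blowdown} and the convergence of the boundaries, each point of $E$ belongs to $\lambda F$ for small $\lambda$. So every ray of $E$ meets $F$. Since $0\notin\overline F$, it also meets $S$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{calibration}]
The set $\bR^n\setminus\partial E$ has finitely many components $W$, because $\reg\partial E$ does. Choose a hypersurface $S_W$ in each of them by Theorem \ref{existence}. On $\lambda S_W$ put $u=\lambda$ if $W\subset E$, and $u=-\lambda$ otherwise. Put $u=0$ on $\partial E$.

Since $S_W$ is transverse to the rays, $u$ is smooth in $W$ with $\nabla u\ne0$. Since $S_W$ is a closed subset of $\bR^n$ contained in $W$, the function $u$ is continuous. In $W$, $\dv T$ is the $\phi$-mean curvature of the leaves, which is zero. By Theorem \ref{known}(iii), $\lambda S_W$ converges to $\partial W$ in $C^1$ near regular points as $\lambda\to0$. Hence $T$ is continuous across $\reg\partial E$, with the value $D\phi(\nu_E)$. It follows that $\dv T=0$ outside the closed $\cH^{n-1}$-null set $\sing\partial E$. Since $T$ is bounded, $\dv T=0$ in $\bR^n$. Finally, $T\cdot\xi\le\phi(\xi)$ for all $\xi$, with equality when $\xi$ is the outer normal of a superlevel set of $u$.
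\end{proof}

\section{Uniqueness}

Throughout this section C3 holds, $E$ is a minimizing cone, and $\Sigma=\partial E\setminus\{0\}$ is smooth. We use the maximum principle of Solomon and White \cite{SW}, which states the following for even elliptic integrands. If the support of a stationary varifold lies on one side of a smooth connected stationary hypersurface and touches it, then the support contains that hypersurface.

\begin{lemma}\label{alternative}
The sets $\Sigma$ and $E$ are connected. If $G\subset E$ is nonempty and minimizing in $\bR^n$, then either $G=E$ or $\overline G\subset E$. In both cases $\lambda G\to E$ as $\lambda\to0$.
\end{lemma}

\begin{proof}
Each component of $\Sigma\cap S^{n-1}$ separates the sphere. If there were more than one, $\bR^n\setminus\partial E$ would have two components $W_1$ and $W_2$ whose closures meet only at the origin. By Lemma \ref{component} and C3, both $W_1$ and $\bR^n\setminus\overline{W_2}$ are minimizing. Theorem \ref{translate}(b) would then give $\dist(W_1\cap B_1(0),W_2)>0$, which is false. So $\Sigma$ and $E$ are connected.

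If $\overline G$ meets $\Sigma$, then $\partial E\subset\partial G$ by \cite{SW}. If it does not, then $\overline G\subset E$ by Theorem \ref{translate}(b). A subsequential limit $G_\infty$ of $\lambda G$, as $\lambda\to0$, has the origin in its boundary. It therefore satisfies $\partial E\subset\partial G_\infty$. It remains to show that $\partial E\subset\partial G$ implies $G=E$, since this can then be applied to $G_\infty$ as well.

Suppose that $\partial E\subset\partial G$ and $G'=E\setminus\overline G\ne\varnothing$. By Lemma \ref{touch} and C3, we have $P_\phi(G;\cdot)=P_\phi(E;\cdot)+P_\phi(G';\cdot)$. If $H\triangle G'\Subset U$, then
\[
P_\phi(G;U)\le P_\phi(E\setminus H;U)\le P_\phi(E;U)+P_\phi(H;U).
\]
Hence $G'$ is minimizing. Take limits $G_\infty$ and $G'_\infty$ of $\lambda G$ and $\lambda G'$ along the same sequence $\lambda\to0$. They are disjoint subsets of $E$, and both of their boundaries contain $\partial E$. Near a point of $\Sigma$ which is regular for both, each of them coincides with $E$ by Lemma \ref{touch}. This is a contradiction.
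\end{proof}

\begin{proof}[Proof of Theorem \ref{uniqueness}]
Let $G\subset E$ be minimizing in $\bR^n$, with $G\ne\varnothing,E$. Put $A_R=\Sigma\cap\{R/2\le|x|\le2R\}$. In what follows $R$ is always large. By Lemma \ref{alternative} and Theorem \ref{known}(iii), outside a large ball $\partial G$ is the inward normal graph over $\Sigma$ of a function $\psi_G>0$. After rescaling $A_R$ to $A_1$, this function tends to zero in $C^3$ as $R\to\infty$. The same holds for $\lambda F$, whose graph function is $\psi_\lambda(x)=\lambda\psi_1(x/\lambda)$.

Each of these functions, and the difference of any two, solves a linear elliptic equation whose rescaled coefficients converge to those of $L$. Since $\Sigma$ is connected, there is $K=K(E,\phi)$ such that every such solution $w$ which is nonnegative outside a ball satisfies
\begin{equation}\label{harnack}
\max_{A_R}w\le K\min_{A_R}w.
\end{equation}
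By Theorem \ref{translate}(a), $\psi_G>\psi_\lambda$ on $A_R$ implies $G\subset\lambda F$ in $B_R(0)$. Likewise, $\psi_G<\psi_\lambda$ on $A_R$ implies $\lambda F\subset G$ in $B_R(0)$.

{\it Step 1: $G$ lies between two leaves.} After a dilation we may assume that $\partial G$ contains a point $x_0$ of $S=\partial F$. Then $\psi_G-\psi_1$ vanishes somewhere in $A_R$. Otherwise, in $B_R(0)$ we would have $G\subset\lambda F$ for some $\lambda>1$, or $\lambda F\subset G$ for some $\lambda<1$, and both are impossible at $x_0$. By \eqref{harnack},
\[
K^{-2}\psi_1\le\psi_G\le K^2\psi_1\qquad\text{on }A_R.
\]
The function $d(R)=\dist(F\cap B_R(0),E^c)$ is nonincreasing. By Theorem \ref{translate}(b) and \eqref{harnack}, it is comparable to the values of $\psi_1$ on $A_R$. Hence there is $c_1>0$ such that, for each $\lambda\ge1$ and all large $R$,
\[
\psi_\lambda\ge c_1\lambda\,\psi_1\quad\text{and}\quad\psi_{1/\lambda}\le(c_1\lambda)^{-1}\psi_1\qquad\text{on }A_R.
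\]
Choose $\Lambda>\max\{1,K^2/c_1\}$. Then $\psi_{1/\Lambda}<\psi_G<\psi_\Lambda$ on $A_R$ for all large $R$, and so $\Lambda F\subset G\subset\Lambda^{-1}F$.

{\it Step 2: The two leaves can be taken equal.} Let
\[
a=\sup\{\lambda:G\subset\lambda F\},\qquad b=\inf\{\lambda:\lambda F\subset G\}.
\]
Then $\Lambda^{-1}\le a\le b\le\Lambda$ and $bF\subset G\subset aF$. Suppose that $a<b$. We have $\partial_\lambda\psi_\lambda(x)=\vartheta(x/\lambda)$, where $\vartheta=\psi_1-x\cdot\nabla\psi_1$ is a positive solution of the equation linearized at $\psi_1$. By the Harnack inequality there are numbers $m_R>0$, and a constant $K'\ge1$ independent of $R$, such that
\[
m_R\le\partial_\lambda\psi_\lambda\le K'm_R\qquad\text{on }A_R,\quad \Lambda^{-1}\le\lambda\le\Lambda.
\]
The nonnegative functions $\psi_G-\psi_a$ and $\psi_b-\psi_G$ have sum at least $(b-a)m_R$. By \eqref{harnack}, one of them is at least $(b-a)m_R/(2K)$ on all of $A_R$. Put $\tau=(b-a)/(4KK')$. For each large $R$, either $\psi_G>\psi_{a+\tau}$ on $A_R$ or $\psi_G<\psi_{b-\tau}$ on $A_R$. One of the two cases occurs along a sequence $R\to\infty$. Hence $G\subset(a+\tau)F$ or $(b-\tau)F\subset G$, contrary to the definition of $a$ and $b$. Therefore $a=b$ and $G=aF$.
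\end{proof}

\section{Regularity of perturbed minimizers}

The first application follows from Theorem \ref{uniqueness} by the blow-up argument of \cite{HS}.

\begin{proof}[Proof of Theorem \ref{removal}]
Suppose that, along a subsequence, $x_j\in\sing\partial E_j$ and $x_j\to x_0\in\Omega$. By Theorem \ref{known}(iii), $x_0\in\sing\partial E$. Since $x_0\notin\partial E_j$, we have $r_j=|x_j-x_0|>0$. Along a further subsequence, $(E-x_0)/r_j$ converges to a minimizing cone $E_0$ which is smooth away from its vertex. Also, $(E_j-x_0)/r_j$ converges to a minimizing set $G\subset E_0$ with a singular point on the unit sphere. By Theorem \ref{uniqueness}, no such $G$ exists.

For the second assertion, enlarge $B$ to a ball $B'\Subset\Omega$ with $\cH^{n-1}(\partial E\cap\partial B')=0$, and take for $E_j$ the sets given by Proposition \ref{approx} in $B'$. Finally, if $n=4$, a minimizing cone has no singular ray by Theorem \ref{known}(ii).
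\end{proof}

We turn to Theorem \ref{generic}. We call $G$ \emph{$\sigma$-conical at $(x,r)$} if there is an area minimizing cone $E_0$ with
\[
\big|\big(((G-x)/r)\triangle E_0\big)\cap B_{1/\sigma}(0)\big|\le\sigma.
\]
We need four known facts about sets which minimize \emph{area} in $\bR^n$.

\begin{itemize}
\item[(A1)] The regular part of the boundary of such a set is connected, and two nested such sets whose boundaries meet are equal \cite{BG,Simon87}.
\item[(A2)] The translations which preserve a singular cone form a subspace of dimension at most $n-8$ \cite{Simons}.
\item[(A3)] For $\gamma<\kappa$ there is $c_\gamma=c_\gamma(n)>0$ such that every positive Jacobi field on the regular part of a singular cone satisfies $\inf_{B_\theta}h\ge c_\gamma\theta^{-\gamma}\inf_{B_1}h$ for $0<\theta<1$. This is the decay estimate of \cite{Simon08,Wang}, combined with the weak Harnack inequality of \cite{BG}; see also \cite{CMS2}.
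\item[(A4)] For $\sigma,\theta\in(0,1)$ there is $N=N(n,\sigma,\theta)$ such that, if $0\in\partial G$, then $G$ is $\sigma/2$-conical at $(0,\theta^j)$ for all but at most $N$ integers $j$. This follows from the monotonicity formula and the density bound, as in \cite{CN}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{generic}]
We may assume that $\eta<1/10$, and it is enough to prove the theorem with $7\eta$ in place of $\eta$. Let $G_t$ be the open representative of $\{u>t\}$, so that $\partial G_t\subset\{u=t\}$ in $\Omega$. Let $\cS$ be the union of the sets $\sing\partial G_t$.

We choose the parameters in the following order: $\theta$ small, then $\sigma<\theta$ small, then $N$ from (A4), then an integer $J\ge8N/\eta$, and finally $\epsilon$ small. For $x\in\cS$ we only consider scales $r\le\epsilon\dist(x,\partial\Omega)$. Such a scale is \emph{good} for $x$ if $G_{u(x)}$ is $\sigma$-conical at $(x,r)$. Fix a compact set $Z\subset\Omega$. The constants $C_Z$ may depend on $Z$, $u$ and all the parameters.

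{\it Step 1: Most scales are good.} If $\epsilon$ is small, then for every $x\in\cS$ and every $r$, at most $N$ of the scales $\theta^jr$, $0\le j<J$, fail to be good. Indeed, counterexamples with $\epsilon\to0$ would converge, after rescaling, to an area minimizing set in $\bR^n$ which violates (A4).

{\it Step 2: Covering $\cS$.} We claim that, for small $\sigma$ and $\epsilon$, the points of $\cS\cap B_r(z)$ for which $r$ is good lie within distance $\theta r$ of an affine subspace of dimension $n-8$.

Otherwise, take counterexamples with $\sigma,\epsilon\to0$, rescaled so that $B_r(z)=B_1(0)$. Pick one such point $x_k$ in each. Along a subsequence $x_k\to x$, and the corresponding sets converge to a singular area minimizing cone $E_0$ with vertex $x$. Let $Y$ be the space of translations which preserve $E_0$. By (A2) and our assumption, there are further such points $y_k\to y$ with $\dist(y,x+Y)\ge\theta$. Their sets converge to a cone $E_1$ with vertex $y$, which is nested with $E_0$.

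Blowing down and using (A1), we get $E_1=E_0+v$ with $v=y-x$. Dilating about $x$ shows that the sets $E_0+sv$, $s>0$, all lie on the same side of $E_0$. So the Jacobi field $v\cdot\nu_{E_0}$ does not change sign. If it were not identically zero, then (A1), Proposition \ref{lower}(a) and Theorem \ref{known}(iv) would make $x$ a regular point. Hence $v\in Y$, a contradiction which proves the claim.

Now sort the points of $\cS\cap B_r(z)$ into at most $2^J$ classes, according to which of the scales $\theta^jr$, $0\le j<J$, are good. Within one class, each ball of radius $\theta^jr$ can be replaced by $C\theta^{8-n}$ balls of radius $\theta^{j+1}r$ at a good scale, and by $C\theta^{-n}$ such balls at any other scale. If $\theta^{-\eta}\ge2C$, Step 1 shows that $\cS\cap B_r(z)$ is covered by at most
\[
(2C)^J\theta^{(8-n)J}\theta^{-8N}\le\theta^{-J(n-8+2\eta)}
\]
balls of radius $\theta^Jr$. By iteration, for all small $\rho$ the set $\cS\cap Z$ is covered by $C_Z\rho^{-(n-8+2\eta)}$ balls of radius $\rho$ centered in $\cS\cap Z$.

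{\it Step 3: A Jacobi field on almost every level.} By the coarea formula, for almost every $t$ the function $u$ is differentiable with $\nabla u\ne0$ at $\cH^{n-1}$-almost every point of $\partial G_t$. Fix such a $t$. As $s\downarrow t$, the sets $G_s$ increase to $G_t$. Their graph functions $\psi_s$ over $\reg\partial G_t$ satisfy $u(y-\psi_s(y)\nu_{G_t}(y))=s$. Hence $\psi_s/(s-t)\to1/|\nabla u|$ almost everywhere. By Remark \ref{linearize}, $1/|\nabla u|$ agrees almost everywhere on $\reg\partial G_t$ with a positive Jacobi field $h_t$.

{\it Step 4: Growth of $h_t$ near $\cS$.} Put $M=\theta^{-\kappa+2\eta}$, and let $\theta$ be so small that $c_{\kappa-\eta}(2\theta)^{-\kappa+\eta}\ge4M$. We claim that the following holds for small $\sigma$ and $\epsilon$. If $r$ is good for $x\in\cS$ and $\partial G_t$ meets $B_{\sigma r}(x)$, then
\begin{equation}\label{growth}
\inf_{B_{\theta r}(x)}h_t\ge M\inf_{B_r(x)}h_t.
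\end{equation}

Otherwise, take counterexamples with $\sigma,\epsilon\to0$. Rescale so that $x=0$ and $r=1$, and normalize the Jacobi fields $h^k$ by $\inf_{B_1}h^k=1$. The sets $G_{u(x)}$ converge to a singular area minimizing cone $E_0$. The sets $G_t$ converge to a set which is nested with $E_0$ and has $0$ in its boundary, hence to $E_0$ by (A1). On the connected manifold $\reg\partial E_0$, the Harnack inequality shows that a subsequence of $h^k$ converges locally uniformly, either to $+\infty$ or to a positive Jacobi field which is at least $1$ in $B_1$. By (A3), the limit is at least $4M$ in $B_{2\theta}$. Since the perimeter measures converge, the area of $\{h^k<2M\}\cap B_{2\theta}$ tends to zero. Proposition \ref{lower}(a) then gives $h^k\ge M$ in $B_\theta$ for large $k$. This contradiction proves \eqref{growth}.

Let $x\in\cS\cap Z$, and suppose that $\partial G_t$ meets $B_\rho(x)$. Starting from a fixed small radius $r_0$, apply \eqref{growth} at every good scale $\theta^jr_0\ge\rho/\sigma$. At the other scales the infimum does not decrease as the ball shrinks. By Step 1, each block of $J$ scales contains at least $(1-\eta)J$ good ones. On $B_{r_0}(x)$, $h_t$ is bounded below by the inverse of the Lipschitz constant of $u$. Since $(\kappa-2\eta)(1-\eta)\ge\kappa-4\eta$, we obtain $h_t\ge C_Z^{-1}\rho^{-\kappa+4\eta}$ in $B_\rho(x)$. By the coarea formula, $|\nabla u|\le C_Z\rho^{\kappa-4\eta}$ almost everywhere in $B_\rho(x)$. Hence
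\begin{equation}\label{osc}
\operatorname{osc}_{B_\rho(x)}u\le C_Z\,\rho^{1+\kappa-4\eta}.
\end{equation}

{\it Step 5: Counting.} We conclude as in \cite{FRS}. For $\rho_i=2^{-i}$, let $N_i(t)$ be the number of balls in the covering of Step 2 which meet $\{u=t\}$. By \eqref{osc},
\[
\int_\bR N_i(t)\,dt\le C_Z\,\rho_i^{-(n-9-\kappa+6\eta)}.
\]
Let $s=\max\{0,\,n-9-\kappa+7\eta\}$. Then $\sum_i\rho_i^sN_i(t)<\infty$ for almost every $t$, and for such $t$ we have $\cH^s(\sing\partial G_t\cap Z)=0$. If $s=0$, this set is empty. Exhausting $\Omega$ by compact sets proves the dimension bound. The last assertion follows because $n-9-\kappa<0$ for $8\le n\le10$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Allard} W. K. Allard, A characterization of the area integrand, Symposia Math. 14 (1974).

\bibitem{BDG} E. Bombieri, E. De Giorgi, E. Giusti, Minimal cones and the Bernstein problem, Invent. Math. 7 (1969).

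\bibitem{BG} E. Bombieri, E. Giusti, Harnack's inequality for elliptic differential equations on minimal surfaces, Invent. Math. 15 (1972).

\bibitem{CN} J. Cheeger, A. Naber, Quantitative stratification and the regularity of harmonic maps and minimal currents, Comm. Pure Appl. Math. 66 (2013).

\bibitem{CMS1} O. Chodosh, C. Mantoulidis, F. Schulze, Generic regularity for minimizing hypersurfaces in dimensions 9 and 10, arXiv:2302.02253.

\bibitem{CMS2} O. Chodosh, C. Mantoulidis, F. Schulze, Improved generic regularity of codimension-1 minimizing integral currents, Ars Inven. Anal. (2024).

\bibitem{CMSW} O. Chodosh, C. Mantoulidis, F. Schulze, Z. Wang, Generic regularity for minimizing hypersurfaces in dimension 11, preprint (2025).

\bibitem{CvdM} U. Clarenz, H. von der Mosel, On surfaces of prescribed $F$-mean curvature, Pacific J. Math. 213 (2004).

\bibitem{DPM} G. De Philippis, F. Maggi, Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law, Arch. Ration. Mech. Anal. 216 (2015).

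\bibitem{DeRosa} A. De Rosa, Lectures on existence and regularity of anisotropic minimal surfaces, arXiv:2608.10275.

\bibitem{ES} N. Edelen, G. Sz\'ekelyhidi, A Liouville-type theorem for cylindrical cones, Comm. Pure Appl. Math. 77 (2024).

\bibitem{FF} H. Federer, W. H. Fleming, Normal and integral currents, Ann. of Math. 72 (1960).

\bibitem{FRS} A. Figalli, X. Ros-Oton, J. Serra, Generic regularity of free boundaries for the obstacle problem, Publ. Math. IH\'ES 132 (2020).

\bibitem{FM} M. Fotouhi, A. Moradifam, General least gradient problems with obstacle, arXiv:1904.07487.

\bibitem{Giusti} E. Giusti, Minimal Surfaces and Functions of Bounded Variation, Birkh\"auser, 1984.

\bibitem{HS} R. Hardt, L. Simon, Area minimizing hypersurfaces with isolated singularities, J. Reine Angew. Math. 362 (1985).

\bibitem{JMN} R. L. Jerrard, A. Moradifam, A. I. Nachman, Existence and uniqueness of minimizers of general least gradient problems, J. Reine Angew. Math. 734 (2018).

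\bibitem{Lohkamp} J. Lohkamp, Minimal smoothings of area minimizing cones, preprint (2018).

\bibitem{MY1} C. Mooney, Y. Yang, A proof by foliation that Lawson's cones are $A_\Phi$-minimizing, Discrete Contin. Dyn. Syst. 41 (2021).

\bibitem{MY2} C. Mooney, Y. Yang, The anisotropic Bernstein problem, Invent. Math. 235 (2024).

\bibitem{Morgan} F. Morgan, The cone over the Clifford torus in $\bR^4$ is $\Phi$-minimizing, Math. Ann. 289 (1991).

\bibitem{SSA} R. Schoen, L. Simon, F. J. Almgren, Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals, Acta Math. 139 (1977).

\bibitem{Simon87} L. Simon, A strict maximum principle for area minimizing hypersurfaces, J. Differential Geom. 26 (1987).

\bibitem{Simon08} L. Simon, A general asymptotic decay lemma for elliptic problems, Handbook of Geometric Analysis, No. 1, International Press, 2008.

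\bibitem{Simons} J. Simons, Minimal varieties in Riemannian manifolds, Ann. of Math. 88 (1968).

\bibitem{SW} B. Solomon, B. White, A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals, Indiana Univ. Math. J. 38 (1989).

\bibitem{Wang} Z. Wang, Mean convex smoothing of mean convex cones, Geom. Funct. Anal. 34 (2024).

\bibitem{Yang} Y. Yang, A halfspace theorem for global anisotropic perimeter minimizers, arXiv:2609.03916.

\end{thebibliography}

\end{document}
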